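# Light spanners and tour length in doubling metrics with logarithmic update time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P$ be a set of $n$ points in a metric space of doubling dimension $d$, subject to insertions and deletions. We deterministically maintain a $(1+\varepsilon)$-spanner of $P$ with constant degree and constant lightness, in $\varepsilon^{-O(d)}\log n$ worst-case time per update. The amortized number of edge changes per update is constant. This answers two questions of Bhore, Conroy and Filtser, whose update time is $(\varepsilon^{-1}\log\Phi)^{O(d)}$ for spread $\Phi$. We then use the spanner to maintain a $(1+\varepsilon)$-approximation of the length of the optimal traveling salesman tour, deterministically, in $O_{\varepsilon,d}(\log n)$ amortized time.

## 1. Introduction

Net-trees give algorithms for doubling metrics whose running times do not depend on the spread $\Phi$, the ratio of the largest to the smallest distance. They can be built in $O(n\log n)$ expected time [HM06, JS18] and updated in $O(\log n)$ time [CG06]. The links between nearby nodes of a net-tree form a *$(1+\varepsilon)$-spanner*, a graph whose path lengths approximate all distances within a factor $1+\varepsilon$.

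These methods do not give constant *lightness*, which is the weight of the spanner divided by that of a minimum spanning tree. The net-tree spanner has lightness $\Theta(\log n)$ even for equally spaced points on a line. Constant lightness is the property behind the fast approximation schemes for the traveling salesman problem (TSP) [RS98, Got15].

### Previous results

Static spanners of constant lightness exist in doubling metrics [Got15, BLW19]. The table gives the best dynamic results for fixed $\varepsilon$ and $d$. *Recourse* is the number of edges changed per update.

| Source | Lightness | Update time | Recourse |
|---|---|---|---|
| [GR08, LL24] | no constant bound | $O(\log n)$ | $O(1)$ in [LL24] |
| [EK24], Euclidean only | $O(1)$ | no sublinear bound | $O(\log\Phi)$ amortized |
| [BCF26] | $O(1)$ | $(\log\Phi)^{O(d)}$ | $O(\log\Phi)$ |
| **This paper** | $O(1)$ | $O(\log n)$ | $O(1)$ amortized |

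Bhore, Conroy and Filtser [BCF26, §5] ask whether the time or the recourse can be made independent of $\Phi$, and whether the exponent of the logarithm can be made independent of $d$. They name $\varepsilon^{-O(d)}\log n$ as the ideal update time.

Static TSP in doubling metrics has an approximation scheme [BGK16], now with running time $O_{\varepsilon,d}(n\log n)$ [BBGH24]. We know of no dynamic scheme for doubling metrics, and of none with logarithmic update time even in the plane. The closest result we know is a randomized scheme for Euclidean Steiner tree with polylogarithmic update time [CGJWX23].

### New results

Let $0<\varepsilon\le 1/10$ and $d\ge1$. The set $P$ starts empty, and $n$ is its current size.

**Theorem 1.** A deterministic algorithm maintains a $(1+\varepsilon)$-spanner of $P$ with maximum degree and lightness $\varepsilon^{-O(d)}$. Each insertion or deletion takes $\varepsilon^{-O(d)}\log n$ time in the worst case. The amortized recourse is $\varepsilon^{-O(d)}$.

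**Theorem 2.** Let $\mathrm{OPT}$ be the length of a shortest tour of $P$. A deterministic algorithm maintains a number in $[\mathrm{OPT},(1+\varepsilon)\mathrm{OPT}]$ in amortized time $2^{\varepsilon^{-O(d^2)}}\log n$ per insertion or deletion.

Theorem 2 maintains the length of the tour, not its list of edges. Section 7 shows that an explicit near-optimal tour needs $\Omega(n)$ changes per update.

**Model.** We use a real RAM with unit-cost $\lfloor\log_2\cdot\rfloor$ and a distance oracle. As in [CG06, GR08, LL24], the oracle also accepts points that have been deleted. This is automatic when points are given by coordinates.

### Approach

As in [BCF26], we add edges where shorter edges fail to provide a good path. We use two thresholds for this decision, and compare the result with a static light spanner. The obstacle is that distance estimates seem to lose accuracy at every scale, which forces a precision depending on the number of scales.

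We show that constant precision suffices. Where $P$ looks like a line, the errors of a suitable recursion telescope. The places where it does not look like a line have total size $O(\mathrm{MST})$. The latter fact is in the spirit of the analyst's traveling salesman theorem [Jon90, DS21], and we give a short direct proof.

For Theorem 2 we combine the patching of a light spanner [RS98] and the removal of heavy balls [BGK16] with well-linked sets, as used for dynamic treewidth [Kor25].

## 2. Tools

Write $|xy|$ for distance, $B(x,r)$ for a closed ball, $w(\cdot)$ for total edge length, and $W$ for the weight of a minimum spanning tree of $P$. Every subset of $P$ has a spanning tree of weight at most $2W$. We often use the *packing bound*: for $\alpha\ge2$, a ball of radius $\alpha r$ contains at most $\alpha^{O(d)}$ points at pairwise distance more than $r$.

We use two published results.

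**Theorem A** (La and Le [LL24, Theorem 1]). For $0<\eta\le1/4$, one can deterministically maintain $\eta^{-O(d)}$ linear orders of $P$ in $\eta^{-O(d)}\log n$ time per insertion or deletion, with constant-time predecessor and successor queries. Updates preserve the relative order of the other points. For all $p,q\in P$, there is an order in which every point between $p$ and $q$ is within $\eta|pq|$ of $p$ or of $q$.

**Theorem B** (Borradaile, Le and Wulff-Nilsen [BLW19]). For $0<\eta\le1/4$, the set $P$ has a $(1+\eta)$-spanner of weight $\eta^{-O(d)}W$.

Let $G$ join the points that are consecutive in some order of Theorem A. It has degree $\eta^{-O(d)}$, and an update changes $\eta^{-O(d)}$ of its edges. Moreover:

**(G)** For distinct $p,q\in P$, some edge $uv$ of $G$ has $|up|,|vq|\le\eta|pq|$.

Theorem A also provides *range search* in any dynamic set $V$. To list $V\cap B(x,R)$, temporarily insert $x$. By (G), its closest neighbor in the graph is a 2-approximate nearest neighbor. Record and delete that neighbor repeatedly while it is within $2R$, and then restore $V$. This takes $O(1+|V\cap B(x,2R)|)$ updates.

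## 3. The spanner

We obtain stretch $1+4\varepsilon$; rescaling $\varepsilon$ gives Theorem 1. Until the end of Section 5, assume that there are at most $N\ge2$ updates, with $N$ known.

Let $\tau=2^\kappa$ be the least power of two that is at least $10^4/\varepsilon$. Maintain $G$ with $\eta=1/(10\tau)$. A *scale* is a number $r=2^i$ with $i\in\mathbb Z$.

### Nodes

An edge of $G$ is *$r$-relevant* if its length is in $[r/4,5r]$. Each edge is relevant at no more than five scales.

For each scale we keep a set $V_r$ of *nodes*, located at present or former points of $P$. When an $r$-relevant edge appears, each of its ends is attached to a node of $V_r$ within distance $r/\tau$. If there is no such node, one is created at that end. A node is destroyed when nothing is attached to it.

Thus an update creates or destroys $\tau^{O(d)}$ nodes over all scales together. The following properties hold, the last by (G).

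- **(V1)** Distinct nodes of $V_r$ are more than $r/\tau$ apart.
- **(V2)** Every node of $V_r$ is within $r/\tau$ of $P$.
- **(V3)** If $p,q\in P$ and $r/3\le|pq|\le4.5r$, then some $r$-relevant edge is attached to nodes within $2r/\tau$ of $p$ and $q$ respectively.

The *bucket* of two nodes of $V_r$ is the list of $r$-relevant edges attached to both.

### Pairs, chains and marks

A *pair* of scale $r$ is an ordered pair $\pi=(a,b)$ of nodes of $V_r$ whose length $|\pi|=|ab|$ lies in $[r/2,4r]$. Its *position* is $a$, and distances to a pair refer to its position.

Put $s=r/\tau$. For $a\in V_r$, let $a^\downarrow$ be the node of $V_s$ nearest to $a$, provided it is within $2s$. Otherwise $a^\downarrow$ is undefined. Ties are broken by a fixed order.

A *chain* for $(a,b)$ is a sequence $a^\downarrow=c_0,\dots,c_m=b^\downarrow$ in which every $(c_{j-1},c_j)$ is a pair of scale $s$ and
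$$|c_0c_j|\ge|c_0c_{j-1}|+s/2. \tag{1}$$
All nodes of a chain lie in $B(a,5r)$.

Some pairs are *marked*. A scale $2^i$ is *forced* if $\lfloor i/\kappa\rfloor$ is divisible by $\lceil\log_2N\rceil$. A pair of scale $r$ is *bought* if $r$ is forced, or if a marked pair of scale $r$ is within $12r$ of it.

Going from small scales to large, define
$$M(\pi)=\min_{\text{chains for }\pi}\ \sum_jL(c_{j-1},c_j),\qquad L(\pi)=\begin{cases}|\pi|&\text{if $\pi$ is bought,}\\ M(\pi)&\text{otherwise,}\end{cases}$$
where an empty minimum is $\infty$. The algorithm maintains one invariant.

**(I)** Marked pairs have $M(\pi)>(1+\varepsilon)|\pi|$. Unmarked pairs have $M(\pi)\le(1+3\varepsilon)|\pi|$.

Marked pairs are bought, so every pair of scale $r$ satisfies
$$L(\pi)\le(1+3\varepsilon)|\pi|\le6r. \tag{2}$$

The bucket of $a',b'\in V_r$ is *active* if some bought pair $(a,b)$ of scale $r$ has $|aa'|,|bb'|\le3r/\tau$. **The spanner $H$ consists of the first edge of each nonempty active bucket.**

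Since $H\subseteq G$, its degree is $\tau^{O(d)}$. By (V2) and (V3), we also have:

**(H)** For each bought pair $(a,b)$ of scale $r$, some edge $uv$ of $H$ has $|ua|,|vb|\le4r/\tau$.

### Stretch

For the analysis, give each node $a\in V_r$ an *anchor* $a^*\in P$. If $a^\downarrow$ is defined, put $a^*=(a^\downarrow)^*$. Otherwise choose a point of $P$ within $r/\tau$ of $a$. Induction on the scale gives $|aa^*|\le3r/\tau$.

**Lemma 3.** If (I) holds, then $H$ is a $(1+4\varepsilon)$-spanner.

*Proof.* We bound $d_H(p,q)$ by induction on $|pq|$. Choose the scale $r$ with $r\le|pq|<2r$. By induction, closer points have stretch at most 2.

Let $(c,c')$ be a bought pair of scale $s\le r$. The edge given by (H) has length at most $|cc'|+8s/\tau$, and its ends are within $7s/\tau$ of $c^*$ and $c'^*$. Hence
$$d_H(c^*,c'^*)\le|cc'|+36s/\tau\le(1+72/\tau)L(c,c').$$
A pair and its chains have the same end anchors. By induction on the scale, $d_H(c^*,c'^*)\le(1+72/\tau)L(c,c')$ therefore holds for every pair of scale at most $r$.

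By (V3) there is a pair $(a,b)$ of scale $r$ with $|ap|,|bq|\le2r/\tau$. Its anchors are within $5r/\tau$ of $p$ and $q$. Using (2),
$$d_H(p,q)\le20r/\tau+(1+72/\tau)(1+3\varepsilon)(|pq|+4r/\tau)\le(1+4\varepsilon)|pq|.\qquad\blacksquare$$

## 4. Lightness

We show that every marking satisfying (I) gives a light spanner.

### Few balls fail to be flat

A set $X$ is *$\delta$-flat* if some map $\varphi:X\to\mathbb R$ satisfies $\big||\varphi(x)-\varphi(y)|-|xy|\big|\le\delta$ for all $x,y\in X$.

Embed $P$ isometrically in $\ell_\infty^n$. A *network* is a finite tree drawn there with straight edges. Crossings in the drawing are not junctions. Let $\mu(\rho)$ be the infimum of the lengths of networks passing within $\rho$ of every point of $P$. The function $\mu$ is nonincreasing, and $0\le\mu\le W$.

**Lemma 4.** Let $0<\delta\le R$, and let $Z\subseteq P$ have pairwise distances more than $20R$. Suppose that no set $P\cap B(z,R)$ with $z\in Z$ is $5\delta$-flat. Then $\delta|Z|\le\mu(\delta)-\mu(9R)$.

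*Proof.* Take a network $T$ passing within $\delta$ of every point of $P$. We shorten it by $\delta|Z|$.

Let $T'$ be a shortest closed connected subset of $T$ such that all of $T$ is within tree distance $\delta$ of $T'$. At each leaf of $T'$, a path of length $\delta$ continues outside $T'$; otherwise we could trim that leaf further. (A single point counts as having no leaves.) These paths are disjoint, and a tree has at least as many leaves as branch points. So passing to $T'$ saves at least $\delta$ per branch point of $T'$.

The balls $B(z,10R)$ are disjoint, so this saving pays for every $z$ whose ball contains a branch point of $T'$.

Process the other points $z$ one at a time. For each $x\in P\cap B(z,R)$, choose a point $x'$ of the tree within $2\delta$ of $x$. Then $x'\in B(z,3R)$.

Suppose all tree distances between such points $x',y'$ were at most $|x'y'|+\delta\le7R$. The subtree spanning them would lie in $B(z,10R)$, and so would be a path. Arclength along it would show that $P\cap B(z,R)$ is $5\delta$-flat.

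Hence some $x',y'$ have tree distance more than $|x'y'|+\delta$. Delete the open initial piece of length $|x'y'|+\delta$ from the path from $x'$ to $y'$, and add the segment $x'y'$. The deleted piece contains no branch point, so the result is a tree. This saves $\delta$ and changes nothing outside $B(z,10R)$.

Every point deleted in such a step is within $7R$ of the surviving point $x'$. The final network therefore passes within $9R$ of every point of $P$. ∎

For the analysis, fix a $(1+\tau^{-2})$-spanner $\Sigma$ of $P$ with weight $\tau^{O(d)}W$, using Theorem B. A pair $(c,c')$ of scale $r$ is *rough* if at least one of the following holds:

- an edge of $\Sigma$ longer than $r/\tau^2$ has an end in $B(c^*,6r)$;
- $P\cap B(c^*,6r)$ is not $(r/\tau^2)$-flat.

Write $r(\pi)$ for the scale of $\pi$.

**Lemma 5.** $\sum_{\pi\text{ rough}}r(\pi)\le\tau^{O(d)}W$.

*Proof.* By (V1) and packing, an edge $e$ of $\Sigma$ makes $\tau^{O(d)}$ pairs rough at each scale $r<\tau^2|e|$. These scales sum to at most $2\tau^2|e|$. This handles the first condition.

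For the second condition, fix $r$. Among the anchors $c^*$ of the pairs satisfying it, choose a maximal set $Z_r$ with pairwise distances more than $120r$. There are at most $\tau^{O(d)}|Z_r|$ such pairs. Lemma 4 gives
$$r|Z_r|\le5\tau^2\big(\mu(r/(5\tau^2))-\mu(54r)\big).$$
Over all scales, the intervals $[r/(5\tau^2),54r]$ overlap $O(\log\tau)$ times. So the differences sum to $O(W\log\tau)$. ∎

### Following a shortest path

Fix a pair $(a,b)$ and a shortest path $\gamma$ in $\Sigma$ from $a^*$ to $b^*$. Let $t(v)$ be the arclength parameter of a vertex $v$ of $\gamma$. Subpaths of $\gamma$ are shortest paths, so
$$|uv|\le|t(u)-t(v)|\le(1+\tau^{-2})|uv|. \tag{3}$$

For a node $c$, let $\hat c$ be a vertex of $\gamma$ nearest to $c^*$, chosen as a function of $c^*$. Put $t(c)=t(\hat c)$. Then $t(c^\downarrow)=t(c)$ exactly, which is what prevents errors from accumulating.

A node $c\in V_r$ is *good* if either

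- $c^*$ is an end of $\gamma$, or
- $|c^*\hat c|\le5r/\tau$, and $t(c)$ is at least $r/2$ from the parameters of both ends.

A pair $\pi=(c,c')$ is good if both nodes are good and its *span* $\sigma(\pi)=t(c')-t(c)$ is positive. The pair $(a,b)$ itself is good. A good node has $|c\hat c|\le8r/\tau$, so by (3) a good pair satisfies
$$\big|\sigma(\pi)-|\pi|\big|\le17r/\tau\le34|\pi|/\tau. \tag{4}$$

**Lemma 6.** A good pair that is not rough has a chain consisting of good pairs. Their spans sum to its span.

*Proof.* Let the pair be $(c,c')$, with scale $r$ and span $\sigma$. Put $s=r/\tau$ and $\delta=r/\tau^2$.

The vertices of $\gamma$ with parameters in $[t(c)-r/2,\,t(c')+r/2]$ lie in $B(c^*,6r)$, as does $c'^*$. The edges at these vertices have length at most $\delta$. So every parameter of $\gamma$ in this interval is within $\delta$ of the parameter of a vertex. Let $\varphi$ witness that $P\cap B(c^*,6r)$ is $\delta$-flat.

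*Step 1: $|c^*\hat c|\le2\delta$.* This is clear if $c^*$ is an end of $\gamma$. Otherwise take vertices $u,v$ with parameters within $\delta$ of $t(c)-r/4$ and $t(c)+r/4$. Then
$$|uc^*|,\,|vc^*|\le r/4+6s,\qquad|uv|\ge r/2-s.$$
It follows that $\varphi(c^*)$ lies between $\varphi(u)$ and $\varphi(v)$. Along $\gamma$ from $u$ to $v$, the value of $\varphi$ moves in steps of at most $2\delta$. Some vertex therefore has value within $\delta$ of $\varphi(c^*)$, and that vertex is within $2\delta$ of $c^*$. The same argument applies to $c'$.

*Step 2: $c^\downarrow$ and $c'^\downarrow$ exist and are good.* Every vertex of $\gamma$ between $\hat c$ and $\hat c'$ has another vertex at distance in $[s/2,2s]$. By (V3), it is within $2\delta$ of a node of $V_s$.

If $c^\downarrow$ were undefined, then $|cc^*|\le s$. A node of $V_s$ would then be within $s+4\delta\le2s$ of $c$, a contradiction. The node $c^\downarrow$ has anchor $c^*$, so it is good by Step 1. The same holds for $c'$.

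*Step 3: the chain.* Let $m=\lfloor\sigma/s\rfloor$ and $t_j=t(c)+j\sigma/m$. The step $\sigma/m$ lies in $[s,2s]$. Put $c_0=c^\downarrow$ and $c_m=c'^\downarrow$. For $0<j<m$, choose a vertex $v_j$ with $|t(v_j)-t_j|\le\delta$, and a node $c_j\in V_s$ within $2\delta$ of $v_j$.

Then $|c_j^*v_j|\le5\delta$. Hence $|c_j^*\hat c_j|\le5\delta$ and, by (3), $|t(c_j)-t_j|\le12\delta$. So each $c_j$ is good, and the values $t(c_j)$ increase. For all $0\le j,l\le m$,
$$\big||c_jc_l|-|t_j-t_l|\big|\le16\delta+24\delta+6\delta<s/100.$$
Thus consecutive nodes form pairs and (1) holds. The spans telescope. ∎

**Lemma 7.** If (I) holds, then $w(H)\le\tau^{O(d)}W$.

*Proof.* Let $\pi$ be a marked pair of scale $r$ that is not rough, and take its path $\gamma$. Build a tree with root $\pi$ whose children are the pairs given by Lemma 6. Expand in the same way every descendant that is neither bought nor rough. The process ends because only finitely many sets $V_r$ are nonempty.

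Non-root internal pairs are not bought, so $M(\pi)$ is at most the sum of $L$ over the leaves. The spans of the leaves sum to $\sigma(\pi)$. The leaves are distinct, since their parameter intervals have disjoint interiors. Apply (4) to the root and the bought leaves, and (2) to the other leaves:
$$(1+\varepsilon)|\pi|<M(\pi)\le(1+70/\tau)|\pi|+6\sum_{\text{rough leaves }\pi'}r(\pi').$$
Therefore
$$r\le\frac{24}{\varepsilon}\sum_{\text{rough leaves }\pi'}r(\pi'). \tag{5}$$

We claim that a pair $\pi'$ is a leaf in only $\tau^{O(d)}$ of these trees. A descendant of a pair of scale $r$ is within $5r(1+1/\tau+\cdots)\le6r$ of it. Suppose $\pi'$ is a leaf for marked pairs $\pi_1,\pi_2$ of scales $r_1<r_2$. Both scales are $r(\pi')$ times a positive power of $\tau$. So in the tree of $\pi_2$, the leaf $\pi'$ has a non-root internal ancestor of scale $r_1$. This ancestor is within $12r_1$ of the marked pair $\pi_1$ and is therefore bought, a contradiction.

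Thus all roots with leaf $\pi'$ have the same scale, and packing proves the claim. Summing (5) and using Lemma 5, which also covers the rough marked pairs, we get
$$\sum_{\pi\text{ marked}}r(\pi)\le\tau^{O(d)}W.$$
At a scale $r$ that is not forced, every active bucket has both nodes within $17r$ of a marked pair of scale $r$, and contributes at most $5r$. These scales therefore contribute $\tau^{O(d)}W$ in total.

It remains to treat the forced scales. If $V_r\ne\emptyset$, then $r\le4W$. Let $Y$ be a maximal subset of $V_r$ with pairwise distances more than $r$. By (V2), $|Y|\le N$ and $(|Y|-1)r/2\le2W$. So scale $r$ contributes at most
$$\tau^{O(d)}r|Y|\le\tau^{O(d)}\min(Nr,8W).$$
The scales $r\le W/N$ give a geometric series with sum $\tau^{O(d)}W$. Only $O(\kappa)$ forced scales lie in $(W/N,4W]$. ∎

## 5. Updates

After updating $G$, we perform the creations and destructions of nodes one at a time. Suppose a node at position $x$ enters or leaves $V_{r_0}$.

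We perform a *sweep* over the scales $r=r_0,\tau r_0,\tau^2r_0,\dots$, ending with the first forced scale in this sequence after $r_0$. At each scale $r$ we do the following.

1. Recompute the down pointers and $M$ for the pairs within $6r$ of $x$.
2. If $r\le\tau r_0$, or if one of these pairs violates (I), perform a *refresh*: for every pair $\pi$ of scale $r$ within $18r$ of $x$, mark $\pi$ if and only if $M(\pi)>(1+2\varepsilon)|\pi|$.
3. Recompute the bought status and $L$ for the pairs within $30r$ of $x$, and update the affected buckets.

**Correctness.** Pairs appear or disappear only at scale $r_0$, within $4r_0$ of $x$. Suppose all changes to pairs at scale $r/\tau$ lie within $30r/\tau$ of $x$. A chain lies within $5r$ of its pair. So at scale $r$, the value $M$ changes only within $6r$ of $x$. Marks then change only within $18r$, and $L$ only within $30r$.

At the final, forced scale, $L$ does not change, so larger scales are unaffected. The sweep therefore restores all definitions and (I).

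**Time.** Store each nonempty $V_r$ in a range search structure, and index these by $r$ in a search tree. Link each node of $V_r$, in both directions, to all nodes of $V_r\cup V_{r/\tau}$ within $100r$. Setting up a new node takes three range searches, hence $\tau^{O(d)}\log N$ time.

At scale $r$, the sweep reads only nodes of $V_r\cup V_{r/\tau}$ within $50r$ of $x$. For the first two scales we find these by range search. At later scales we follow links from a node of $V_{r/\tau}$ within $30r/\tau$ of $x$. If there is no such node, nothing changed at that scale and we stop.

Each $M(\pi)$ is a shortest-path computation in an acyclic graph of size $\tau^{O(d)}$. A sweep visits $O(\log N)$ scales, and an update causes $\tau^{O(d)}$ sweeps. The worst-case update time is $\tau^{O(d)}\log N$.

**Lemma 8.** The number of refreshes is at most four times the number of sweeps.

*Proof.* Each sweep has two compulsory refreshes. Call the others *triggered*.

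Consider a scale $r>\tau r_0$ in some sweep. The sets of chains at this scale do not change. By (1), a chain has at most 121 pairs within $30r/\tau$ of $x$. So the largest change in $M$ at scale $r$ is at most 121 times the largest change in $L$ at scale $r/\tau$.

At a scale without a refresh, $L$ changes by no more than $M$ does. At a scale with a refresh, $L$ changes by at most six times the scale, by (2). Hence, if the sweep's last refresh below $r$ was at $r/\tau^m$, every change of $M$ at scale $r$ satisfies
$$|\Delta M|/r\le6(121/\tau)^m. \tag{6}$$

Now let a pair $\pi$ trigger a refresh at scale $r$. Since $\pi$ was last refreshed, $M(\pi)$ has moved by at least $\varepsilon|\pi|\ge\varepsilon r/2$. Charge the refresh to the sweeps that changed $M(\pi)$ during this period, including the current one. Their centers are within $6r$ of $\pi$. Bound (6) applies to each of them, because a compulsory refresh at scale $r$ would have included $\pi$.

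A sweep is charged at most once per scale. Indeed, suppose it is charged first through $\pi_1$ and later through $\pi_2$. These pairs are within $12r$ of each other. So $\pi_2$ was within $18r$ of the center of the refresh triggered by $\pi_1$, and was refreshed then. Its later charge cannot reach back to that sweep.

Let $R$ count all refreshes and $T$ the triggered ones. Attribute each term (6) to the refresh at scale $r/\tau^m$. Then
$$\frac{\varepsilon}{2}\,T\le R\sum_{m\ge1}6(121/\tau)^m\le\frac{\varepsilon}{4}\,R.$$
So at least half of all refreshes are compulsory. ∎

The graph $H$ changes only through refreshes and changes of $G$, each of which affects $\tau^{O(d)}$ edges. The amortized recourse is therefore $\tau^{O(d)}$.

**Removing $N$.** We use standard global rebuilding, in phases of $\Theta(n)$ updates.

In the first half of a phase, we fill a new copy of the structure with $N=\Theta(n)$. We move $O(1)$ points per update and apply the real updates to both copies. In the second half, we empty the old copy at the same rate, and still apply real deletions to it.

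We output the union of the two spanners. Each copy always holds a subset of $P$, and at least one holds all of $P$. All bounds change by constant factors. This proves Theorem 1. ∎

## 6. The length of the optimal tour

For a connected graph $J$, let $\operatorname{tsp}(J)$ be the length of a shortest closed walk visiting all its vertices. Such a walk can be chosen to use each edge at most twice.

Take $H$ from Theorem 1, with lightness at most $\Lambda=\varepsilon^{-O(d)}$. Put $w=w(H)$ and $\theta=\varepsilon/\Lambda$. Then
$$\operatorname{tsp}(H)\le(1+\varepsilon)\mathrm{OPT},\qquad\theta w\le\varepsilon\,\mathrm{OPT}.$$
We will maintain a value $v$ with
$$\mathrm{OPT}-O(\theta w)\le v\le\operatorname{tsp}(H)+O(\theta w), \tag{7}$$
in time $2^{\varepsilon^{-O(d^2)}}\log n$ per edge change of $H$. Since $H$ has constant amortized recourse, adding $O(\theta w)$ to $v$ and rescaling $\varepsilon$ then proves Theorem 2.

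We rebuild after every $\Theta(n)$ updates. Between rebuildings, fix $N=\varepsilon^{-O(d)}n$ with $N\ge\max(|P|,|E(H)|,10^5/\theta)$.

### 6.1 A layered graph

For each $u=N^j$ with $j\in\mathbb Z$, *window* $u$ holds the edges of $H$ with length in $[u/N,uN^4]$. An edge lies in at most six windows. We maintain the structure below for every nonempty window.

We read the answer only from the *main* window, for which the longest edge of $H$ has length in $(uN^3,uN^4]$. All estimates of weight below concern the main window. The invariants and time bounds hold in every window.

Rescale so that $u=1$. In the main window we have $N^2\le\theta w$, and the omitted edges have total length less than 1.

Let $r_i=100^i$, and let $h=O(\log N)$ be least with $r_h\ge N^5$. We keep a net-tree with levels $X_0,\dots,X_h$:

- Nodes of $X_i$ are more than $r_i$ apart.
- Each end of a window edge is attached to a *leaf*, a node of $X_0$, within distance 1.
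- For $i<h$, each node of $X_i$ has a parent in $X_{i+1}$ within $r_{i+1}$.

As before, nodes are created when needed and destroyed when nothing is attached to them. A level-$i$ ancestor is within $2r_i$ of its descendants.

We define a simple graph $\Gamma$ on nodes, with distances as edge lengths. For a window edge $e$, let $j$ be largest with $r_j\le\max(1,\theta|e|)$. Put into $\Gamma$ the tree paths from the two leaves of $e$ up to level $j$. Join the tops of these paths by an edge if they are distinct. Finally, join every two leaves at distance at most 3. Summing along the tree paths gives
$$\sum_{y\in V(\Gamma)}r_{\operatorname{level}(y)}=O(\theta w). \tag{8}$$

**Lemma 9.** In the main window, $\Gamma$ is connected and $\operatorname{tsp}(\Gamma)\le\operatorname{tsp}(H)+O(\theta w)$. Every point of $P$ is within distance 2 of a leaf.

*Proof.* Take an optimal walk in $H$. Replace each window edge $e$ by its path up, across and down in $\Gamma$, at extra cost $O(\theta|e|+1)$. A maximal run of omitted edges joins two points at distance less than 1, and their leaves are equal or adjacent. This gives a closed walk in $\Gamma$ at total extra cost $O(\theta w)$.

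The tree edges and leaf-to-leaf edges have total weight $O(\theta w+N^2)=O(\theta w)$. They connect every vertex to this walk, so adding each of them twice makes the walk spanning.

Finally, every point of $P$ reaches an end of a window edge through omitted edges. ∎

Let $\ell$ be least with $100^\ell\ge200/\theta$. An edge of $\Gamma$ whose higher end has level $j$ is assigned to *round* $j+\ell\le h$. The construction gives three properties.

- An edge of round $i$ has length at most $r_i$.
- The edges at a level-$j$ node have round $j+\ell$ or $j+\ell+1$.
- A ball of radius $10r_i$ contains at most $\beta=\theta^{-O(d)}$ nodes incident with edges of round $i$.

### 6.2 Well-linked sets

We will identify some vertices of $\Gamma$. Edges keep their lengths and their original end positions. Statements that an edge set meets a ball, lies in a ball, or has some diameter refer to these positions.

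For an edge set $A$, its *boundary* $\partial A$ consists of the current vertices incident both with $A$ and with an edge of $\Gamma$ outside $A$. The other vertices of $A$ are *interior*. The function $\lambda(A)=|\partial A|$ is symmetric and submodular. Consequently it also satisfies
$$\lambda(A\setminus B)+\lambda(B\setminus A)\le\lambda(A)+\lambda(B).$$

The edges will be partitioned into indivisible *atoms*, and all sets in this subsection are unions of atoms. A set $B$ is *well-linked* if every partition $(A,A')$ of $B$ has $\max(\lambda(A),\lambda(A'))\ge\lambda(B)$. Parts (a) and (b) below are standard; compare [Kor25].

**Lemma 10.**

(a) Let $B$ be well-linked, and let $(A,A')$ partition a set containing $B$. Then $B$ can be moved entirely to one side without increasing $\lambda(A)$ or $\lambda(A')$.

(b) A disjoint union of well-linked sets is well-linked if the defining inequality holds for all partitions that split none of these sets.

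(c) Identifying vertices, none of which is interior to $B$, preserves the well-linkedness of $B$.

*Proof.* (a) Assume without loss of generality that $\lambda(A\cap B)\ge\lambda(B)$. Submodularity gives $\lambda(A\cup B)\le\lambda(A)$. Since $B\setminus A'=A\cap B$, the displayed inequality gives $\lambda(A'\setminus B)\le\lambda(A')$.

(b) Apply (a) to each of the sets in turn.

(c) For a partition $(A,A')$ of $B$, the difference $\lambda(A)-\lambda(B)$ equals
$$\#\{\text{interior vertices of $B$ touching both sides}\}-\#\{\text{vertices of $\partial B$ not touching $A$}\}. \tag{9}$$
Identification leaves the first term unchanged and cannot increase the second. ∎

### 6.3 The decomposition

We use a threshold $k\ge2\beta$, chosen in Lemma 12. Let $k'=2^{Cd}k$ for a sufficiently large absolute constant $C$.

After round $i$, the edges of rounds at most $i$ are *processed*. They are partitioned into atoms, the atoms into *blocks*, and the blocks into *groups*. There is one group $g_x$, possibly empty, for each $x\in X_i$. We maintain three invariants.

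- **(T1)** $g_x$ lies in $B(x,5r_i)$, and $\lambda(g_x)\le k'$.
- **(T2)** Each group consists of at most $2^{k'}$ blocks, all well-linked.
- **(T3)** The nodes identified into any one vertex have diameter at most $r_i$.

Round 0 is empty. For $i\ge1$, put $r=r_i$ and call the objects of round $i-1$ *old*. Old groups have diameter at most $r/10$. Round $i$ has four steps, with all ties broken by a fixed order of the nodes.

1. **Cut.** For each $x\in X_i$, consider the unions of old blocks that lie in $B(x,5r)$ and include every old block meeting $B(x,2r)$. Let $S_x$ be one minimizing $\lambda$. Call $x$ *heavy* if $\lambda(S_x)>k$, and *light* otherwise.
2. **Freeze.** Every old group meeting $B(x,5r)$ for some heavy $x$ is *frozen*: it becomes a single atom and a single block. Assign each boundary vertex of a frozen group to the first frozen group having it on its boundary. Identify the vertices assigned to the same group into one new vertex, called a *hub*.
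3. **Regroup.** Put each unfrozen old block into $g_x$ for the first light $x$ whose set $S_x$ contains it. Put each frozen group $g_y$ into the group of the parent of $y$. Make each edge of round $i$ an atom and a block, and put it into the group of the level-$i$ ancestor of one of its ends.
4. **Split.** Recursively split each group into two unions of blocks, as long as both parts have smaller $\lambda$ than the set being split. The final parts are the new blocks. Keep the tree of splits.

Step 3 is well defined. An unfrozen old group $g_y$ lies in $B(x,2r)$ for the parent $x$ of $y$. If $g_y$ is nonempty, then $x$ is light and $g_y\subseteq S_x$.

Every node in a hub created in round $i$ has an edge of an earlier round, so it has no edge of a round later than $i$. This gives:

**(U)** At the start of round $i$, a vertex incident with both a processed and an unprocessed edge is an original node with an edge of round $i$.

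**Lemma 11.** Invariants (T1)–(T3) hold after every round.

*Proof.* A new hub has diameter at most $r/10+2r_{i-1}\le r$, which gives (T3). Everything put into $g_x$ lies in $B(x,5r)$.

At most $2^{O(d)}$ vertices of $\partial g_x$ are new hubs. By (U), at most $\beta$ others touch an edge of round $i$ or later. Every remaining vertex of $\partial g_x$ touches only unfrozen old blocks. One of these blocks went to $g_x$, and another went to some $g_y$ with $y\ne x$ and $|xy|\le11r$.

Let $z$ be the earlier of $x$ and $y$. Then $S_z$ contains one of the two blocks and not the other, so the vertex lies in $\partial S_z$. Since $z$ is light, packing gives
$$\lambda(g_x)\le2^{O(d)}(k+1)+\beta\le k'.$$

The blocks entering Step 4 are well-linked, either by Lemma 10(c) or because they are single atoms. The tree of splits has depth at most $k'$, and its leaves are well-linked by Lemma 10(b). ∎

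Let $\Gamma'$ be the graph after round $h$.

**Lemma 12.** For a suitable $k=\varepsilon^{-O(d^2)}$, the value $v=\operatorname{tsp}(\Gamma')$ in the main window satisfies (7).

*Proof.* Let $D=\sum_ir_i\cdot\#\{\text{heavy }x\in X_i\}$. We first bound $D$.

Give an original level-$j$ node the budget $2r_{j+\ell+1}$, and give a hub of round $i$ the budget $3r_i$. A heavy node causes $2^{O(d)}$ hubs. By (8), the total budget is at most $O(w)+2^{O(d)}D$.

A vertex is *consumed* when, after its creation, it touches a group being frozen. It then either becomes interior to an atom or is replaced by a new hub. In both cases it is never a boundary vertex again. Until it is consumed, its budget bounds the diameter of the union of the atoms touching it.

Let $x$ be heavy in round $i$, and consider the state at the start of that round. For $\rho\in[3r,4r]$, let $S(\rho)$ be the union of the processed atoms meeting $B(x,\rho)$. Apply Lemma 10(a) to each old block that $S(\rho)$ splits. Blocks have diameter at most $r/10$, so the result is one of the sets considered in Step 1. Therefore
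$$\lambda(S(\rho))\ge\lambda(S_x)>k.$$

By (U), at most $\beta$ vertices of $\partial S(\rho)$ touch unprocessed edges. Each of the others touches one processed atom that meets $B(x,\rho)$ and one that does not. For a given vertex, this happens on a set of radii whose measure is at most its budget. Integrating over $\rho$ shows that these vertices have total budget at least $(k-\beta)r$.

All these vertices are consumed in this round, and each is counted by at most $2^{O(d)}$ heavy nodes. Hence
$$(k-\beta)D\le2^{O(d)}(w+D).$$
For $k$ larger than a suitable $2\beta+2^{O(d)}$, this gives $D\le2^{O(d)}w/k$.

Next we bound the cost of undoing the identifications. A hub of round $i$ merges at most $k'$ vertices, each containing a node of one frozen group. For $0<\zeta\le1/2$, connecting these nodes through a $\zeta r_i$-net costs at most $(k'\zeta+\zeta^{-O(d)})r_i$. Together these connections form a forest $F$ with one tree spanning each vertex of $\Gamma'$, and
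$$w(F)\le2^{O(d)}\big(\zeta+\zeta^{-O(d)}/k\big)w.$$
Choose $\zeta=\theta\,2^{-O(d)}$ and then $k=\zeta^{-O(d)}=\varepsilon^{-O(d^2)}$, so that $w(F)\le\theta w$.

Identification cannot increase the optimum, so Lemma 9 gives the upper bound in (7).

For the lower bound, lift the edges of an optimal walk of $\Gamma'$ to $\Gamma$. Each tree of $F$ contains an even number of odd-degree nodes. Adding each edge of $F$ once or twice therefore makes the lifted multigraph connected and Eulerian. Visit the points of $P$ by detours from their nearest leaves, and shortcut. This gives $\mathrm{OPT}\le v+2w(F)+4N$. ∎

### 6.4 Maintaining the value

**Tables.** We use the standard connectivity dynamic program. A *partial solution* on an edge set $A$ gives each edge multiplicity 0, 1 or 2. Every interior vertex must have even degree and be connected to $\partial A$. If $\partial A$ is empty, we require instead that all degrees be even and all vertices of $A$ be connected.

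The *signature* of a partial solution records the degree parities on $\partial A$ and the partition of $\partial A$ into components. The *table* of $A$ gives the minimum cost of each signature. Tables of disjoint sets can be combined, and adjusted for identifications of boundary vertices, in time exponential in a polynomial of the boundary sizes.

We store the table of each block. To compute it for a new block $B$, combine the sets $B\cap A$, where $A$ moves up the tree of splits of each nearby old group. By submodularity, these sets have boundary size at most $2k'$. Then combine the results for the $2^{O(d)}$ nearby old groups and the new edges. All intermediate boundaries have size at most $2^{O(d)}k'$. The table of a frozen group is obtained from its own tree of splits.

In the main window $P$ has diameter at most $r_h$, so $|X_h|\le2^{O(d)}$. Combining the final groups in the same way gives $\operatorname{tsp}(\Gamma')$.

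**Local work.** Step 1 is a minimum vertex cut computation in the incidence graph of the nearby blocks and their boundary vertices. Unprocessed edges are placed on the outer side. This graph has size $2^{O(k')}$.

To split a set $B$ in Step 4, try all disjoint subsets $U,U'$ of $\partial B$, which are required to touch only the first and only the second side respectively. Use a minimum cut to minimize the number of interior vertices touching both sides. By (9), a split exists exactly when this minimum is less than $\min(|U|,|U'|)$ for some choice of $U,U'$.

Thus the work for one node $x\in X_i$ takes $2^{\varepsilon^{-O(d^2)}}$ time.

**Locality.** Keep a record for each $x\in X_i$. It holds the outcomes of Steps 1–4 at $x$, expressed in terms of old blocks and new edges, together with the boundaries and tables of the new blocks. A hub is named by its round and the center of its frozen group.

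By (T1), (T3) and (U), this record is determined by the following data within distance $O(r_i)$ of $x$:

- the records of round $i-1$;
- the net-tree at levels $i-\ell-1,\dots,i$;
- the edges of rounds $i$ and $i+1$.

Inserting or deleting a window edge $pq$ changes the last two items only within $O(r_i)$ of $p$ or $q$. Since $r_{i-1}=r_i/100$, induction shows that the changed records of round $i$ also lie within $O(r_i)$ of $p$ or $q$. There are $2^{O(d)}$ of them.

We find the nearby nodes at all levels by one range search in $X_h$ for each of $p$ and $q$, followed by a descent through the lists of children. We update $\Gamma$ using reference counts, and then recompute the affected records from the bottom up.

There are $h=O(\log N)$ rounds, so an edge change costs $2^{\varepsilon^{-O(d^2)}}\log n$. This proves Theorem 2. ∎

## 7. Explicit tours need linear recourse

**Proposition 13.** Maintaining the edges of a $1.01$-approximate tour requires $\Omega(n)$ amortized changes per update, even in the Euclidean plane.

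*Proof.* Take the points $(i,\,i\bmod2)$ for $0\le i\le m$. Call an edge between consecutive points *short*. Short edges have length $\sqrt2$, and all others have length at least 2. Let $z$ be the number of short edges in the tour.

The optimum is $2m+O(1)$. A tour travels horizontal distance at least $2m$, so its length is at least $2m+(\sqrt2-1)z$. Hence $z\le m/20+O(1)$.

Now insert $(0,m)$ and $(m,m)$. The optimum is at most $(3+\sqrt2)m+O(1)$. Any tour has at least three edges at the new points, each of length at least $m-1$, and at least $m-1$ other edges. Its length is at least $5m-(2-\sqrt2)z-O(1)$. Hence $z\ge0.9m-O(1)$.

Repeatedly inserting and deleting the two points proves the claim. ∎
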